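\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bp}{\noindent{\it Proof.}\ }
\newcommand{\ep}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Riesz transform and uniform rectifiability in infinite dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an Ahlfors regular measure in a Hilbert space, or in any superreflexive Banach space, whose Riesz transform is bounded in $L^2$ has integer dimension and is uniformly rectifiable. In Euclidean spaces this gives a solution of the David--Semmes problem with bounds independent of the ambient dimension. The version of the theorem in which only the constant function is tested characterizes superreflexivity.
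\end{abstract}

\section{Introduction}

Let $X$ be a real Banach space, $s>0$, and $K(x):=x/\|x\|^{s+1}$. For a Radon measure $\mu$ on $X$ with support $E$, the truncations of the $s$-Riesz transform are
\[
R_\eps(f\mu)(x):=\int_{\|x-y\|>\eps}K(x-y)f(y)\,d\mu(y),\qquad
R_{\eps,r}\,\mu(x):=\int_{\eps<\|x-y\|\le r}K(x-y)\,d\mu(y).
\]
We call $\mu$ {\it $s$-regular} if $\diam E>0$ and, for all $x\in E$,
\begin{equation}\label{reg}
\mu(B(x,r))\le C_0r^s\quad (r>0),\qquad \mu(B(x,r))\ge C_0^{-1}r^s\quad(0<r\le\diam E).
\end{equation}
Balls are open. If the operators $f\mapsto R_\eps(f\mu)$ are uniformly bounded from $L^2(\mu)$ to $L^2(\mu;X)$, then taking for $f$ the indicator of $B(x,2r)$ we get
\begin{equation}\label{test}
\int_{B(x,r)}\|R_{\eps,r}\,\mu\|\,d\mu\le C_1r^s,\qquad x\in E,\quad 0<\eps<r.
\end{equation}

For integer $s$ and $x\in E$, flatness is measured by
\[
\beta(x,r):=\frac1r\,\inf_P\,\max\Big\{\sup_{y\in E\cap B(x,r)}\dist(y,P),\ \sup_{y\in P\cap B(x,r)}\dist(y,E)\Big\},
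\]
where $P$ runs over the affine $s$-planes through $x$.

In the Euclidean space $\RR^m$, it was proved in \cite{Vi} that boundedness of the Riesz transform on an $s$-regular measure forces $s\in\ZZ$. The question of David and Semmes \cite{DS}, whether it also forces uniform rectifiability, was answered for $s=1$ in \cite{MMV} and for $s=m-1$ in \cite{NTV}. A solution in the remaining cases has recently been announced in \cite{O}. These results concern a fixed $\RR^m$. The symmetrization method for $s\le1$ (\cite{MMV}, \cite{Pr}) is insensitive to $m$. For $s>1$, however, even the integrality of $s$ is proved by descending from $\RR^m$ one hyperplane at a time, and in a Hilbert space this descent need not end. To our knowledge, neither conclusion was known there.

We obtain both, in every superreflexive space, and in particular in $L^p$, $1<p<\infty$. By Pisier's theorem \cite{Pi1}, for such a space there are $q\ge2$ and $C_X$ with
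\begin{equation}\label{cot}
\sum_k\|M_{k+1}-M_k\|_{L^q(X)}^q\le C_X\sup_k\|M_k\|^q_{L^q(X)}
\end{equation}
for all $X$-valued martingales. In a Hilbert space $q=2$ and $C_X=1$.

\begin{theorem}\label{tMain}
Let $X$ be superreflexive and let $\mu$ be an $s$-regular measure on $X$ satisfying \eqref{test}. Then $s\in\ZZ$, and for every $\eps>0$
\begin{equation}\label{bwgl}
\int_{B(x,R)}\int_0^R{\bf 1}_{\{\beta(y,r)>\eps\}}\,\frac{dr}{r}\,d\mu(y)\le CR^s,\qquad x\in E,\quad 0<R\le\diam E,
\end{equation}
where $C$ depends only on $s,C_0,C_1,\eps,q$ and $C_X$.
\end{theorem}

Condition \eqref{bwgl} is the bilateral weak geometric lemma of \cite{DS}. It implies that, outside a Carleson set of pairs $(y,r)$, the ball $E\cap B(y,r)$ is as close as we wish, in the rescaled Gromov--Hausdorff distance, to a ball of an $s$-dimensional normed space. By \cite{BHS}, an $s$-regular metric space with this property is uniformly rectifiable: a fixed proportion of each ball of radius $r\le\diam E$ is the image of a subset of $B(0,r)\subset\RR^s$ under a map with uniformly bounded Lipschitz constant.

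We also prove a converse. Since ultrapowers of superreflexive spaces are superreflexive, it shows that Theorem~\ref{tMain} holds in all ultrapowers of $X$ if and only if $X$ is superreflexive.

\begin{theorem}\label{tConv}
If $X$ is not superreflexive, then for every sufficiently small $s\in(0,1)$ an ultrapower of $X$ carries an $s$-regular measure with $\sup_{x\in E}\sup_{\eps<r}\|R_{\eps,r}\,\mu(x)\|<\infty$.
\end{theorem}

Our dimension bound bears some resemblance to the argument of Mayboroda and Volberg \cite{MV}, which builds on \cite{RT}. Their idea is to use only the variation of the Riesz transform between nearby points. Remote scales are handled by a Taylor estimate for the kernel. A configuration with too many independent directions is then tested at a doubling scale, where it is incompatible with the growth of $\mu$. In \cite{MV} this rules out more than $s$ directions. We start from weaker information and rule out more than $N(s,C_0)$ directions (Proposition~\ref{pFin}), which is enough to return to finite dimensions. The count is done with quadratic forms, as in \cite{CM} and \cite{Kl}.

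Other ingredients also have earlier sources. Oscillation coefficients and reflectionless limits come from \cite{JN}, and flat balls are found as in \cite{Vi} and \cite{NTV}. Flatness is propagated by De Giorgi's method of linearizing the height function, which we understand to be the decisive step in \cite{O} as well. We claim no novelty for these steps in a fixed Euclidean space. They are proved below for an arbitrary norm, and no result of \cite{O} is used.

Let us point out that full $L^2$ boundedness does not suffice in every Banach space. Let $\lambda=2^{-1/s}$, and let $\mu$ be the law of $\sum_k\lambda^k\omega_ke_k\in c_0$, where the $\omega_k$ are independent and uniform on $\{0,1\}$. Two such points are at distance $\lambda^k$, where $k$ is the first index at which they differ. Hence $\mu$ is $s$-regular, and every coordinate of $R_\eps(f\mu)$ is bounded by a fixed multiple of the dyadic maximal function of $f$. This works for every $s>0$. In contrast, the hypothesis of \cite{MV} needs no assumption on $X$.

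\begin{theorem}\label{tLim}
Let $\mu$ be an $s$-regular measure on an arbitrary Banach space. If $R_{\eps,2\eps}\,\mu(x)\to0$ as $\eps\to0$ for $\mu$-a.e.\ $x$, then $s\in\ZZ$.
\end{theorem}

Finally, the lower bound in \eqref{reg} is used throughout, and we make no claim about measures of zero lower density.

\section{Preliminary estimates}

Constants depend only on $s$ and $C_0$ unless otherwise indicated. We normalize so that $0\in E$ and write $B_R:=B(0,R)$. A {\it test function} is a Lipschitz function $\varphi$ on $E$ with bounded support and $\int\varphi\,d\mu=0$. Put
\[
H_R(u):=\int\frac{|u(y)|^2\,d\mu(y)}{(1+\|y\|/R)^{s+3}},\qquad
\cE_R(u):=\iint_{B_R\times B_R}\frac{|u(x)-u(y)|^2}{\|x-y\|^{s+1}}\,d\mu(x)\,d\mu(y).
\]
Suppose these are finite for all $R$. For a test function $\varphi$ supported in $B=B(z,r)$, $z\in E$, let
\begin{align}
\Lambda(u,\varphi):={}&\frac12\iint_{2B\times2B}\frac{(u(x)-u(y))(\varphi(x)-\varphi(y))}{\|x-y\|^{s+1}}\,d\mu(x)\,d\mu(y)\nonumber\\
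&+\int_B\varphi(x)\int_{X\setminus2B}\Big(\frac{u(x)-u(y)}{\|x-y\|^{s+1}}+\frac{u(y)}{\|z-y\|^{s+1}}\Big)\,d\mu(y)\,d\mu(x).\label{lam}
\end{align}
The last integrand is at most
\begin{equation}\label{tay}
C|u(x)|\,\|y-z\|^{-s-1}+Cr|u(y)|\,\|y-z\|^{-s-2}
\end{equation}
in absolute value, so both terms converge by the Cauchy--Schwarz inequality.

Let $\chi(t):=\min(1,(2-t)_+)$. Since $\varphi$ has mean zero, $\Lambda(u,\varphi)$ is the limit as $\rho\to\infty$ of the first term of \eqref{lam}, taken over $X\times X$ with the extra factor $\chi(\|x-y\|/\rho)$. Thus it does not depend on $B$, and $\Lambda(1,\varphi)=0$. We call $u$ {\it harmonic} if $\Lambda(u,\varphi)=0$ for all test functions.

The same formula defines the vector $\Lambda(\id,\varphi)\in X$, where $\id(x)=x$. For $A\ge1$ set
\[
\omega_A(x,r):=\sup\big\{r^{-s}\|\Lambda(\id,\varphi)\|:\ \varphi\mbox{ a test function supported in }B(x,Ar),\ {\rm Lip}\,\varphi\le1/r\big\}.
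\]
The function $F_{t,\rho}:=\int_1^2R_{\tau t,\tau\rho}\,\mu\,d\tau$ is the convolution of $\mu$ with $K(x)(\chi(\|x\|/\rho)-\chi(\|x\|/t))$. By antisymmetry at small scales and the smoothness of $K$ at large scales, every $\varphi$ in the definition of $\omega_A(x,r)$ satisfies
\begin{equation}\label{app}
\Big\|\Lambda(\id,\varphi)-\int\varphi\,F_{t,\rho}\,d\mu\Big\|\le C(A)\,r^s\Big(\frac tr+\frac r\rho\Big),\qquad t\le r,\quad\rho\ge4Ar.
\end{equation}

By \cite{HK}, $E$ carries finitely many dyadic systems with the following properties. Each is a nested sequence of partitions of $E$. A cube $Q$ of generation $k$ has a center $x_Q\in Q$ and a radius $r_Q=C\delta^k$, with
\[
E\cap B(x_Q,c_0r_Q)\subset Q\subset B(x_Q,r_Q/2).
\]
Every ball of $E$ lies in a cube of comparable radius from one of the systems. The number of systems and all the constants depend only on $s$ and $C_0$. We fix one system $\mathcal D$ and consider only its cubes with $r_Q\le\diam E$. Call $Q\in\mathcal D$ {\it $A$-good} if $\omega_A(x_Q,r_Q)\le1/A$ and $Ar_Q\le\diam E$, and {\it $A$-bad} otherwise.

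\begin{proposition}\label{pCar}
Under the hypotheses of Theorem~\ref{tMain}, for every $Q_0\in\mathcal D$,
\[
\sum_{Q\subset Q_0,\ Q\ A\text{-bad}}\mu(Q)\le C(A,C_1,q,C_X)\,\mu(Q_0).
\]
\end{proposition}

\bp
The cubes with $Ar_Q>\diam E$ belong to boundedly many generations. Take a finite family of the other bad cubes in $Q_0$, and for each of them a function $\varphi_Q$ witnessing that it is bad. By \eqref{app}, if $t$ is small and $\rho$ is large, then $F:=F_{t,\rho}$ satisfies $\|\int\varphi_QF\,d\mu\|\ge r_Q^s/(2A)$ for all cubes of the family.

For $r\le a<b$, the oscillation of $R_{a,b}\,\mu$ on a ball of radius $r$ is at most $C$. Together with \eqref{test}, this bounds the mean oscillation of $F$ on all balls of radius less than $\rho$, independently of $t$ and $\rho$. Let $\Delta_jF$ be the martingale differences of $F$ in one of the dyadic systems, and let $S$ be a cube of that system with $r_S<\rho$. The John--Nirenberg inequality and \eqref{cot} give
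\begin{equation}\label{jn}
\sum_{j\ge{\rm gen}(S)}\int_S\|\Delta_jF\|^q\,d\mu\le C\mu(S).
\end{equation}

Now choose a cube $\widehat Q\supset E\cap B(x_Q,Ar_Q)$ of radius comparable to $Ar_Q$, and let $k$ be its generation. The function $\varphi_Q$ has mean zero on $\widehat Q$, and it oscillates by at most $C(A)\delta^i$ on cubes of generation $k+i$. Hence
\[
\frac{r_Q^s}{2A}\le C(A)\sum_{i\ge0}\delta^i\int_{\widehat Q}\|\Delta_{k+i}F\|\,d\mu,
\qquad\mbox{and so}\qquad
\mu(Q)\le C(A,q)\sum_{i\ge0}\delta^i\int_{\widehat Q}\|\Delta_{k+i}F\|^q\,d\mu
\]
by H\"older's inequality. Each $\widehat Q$ comes from at most $C(A)$ cubes $Q$, and all of them lie in boundedly many cubes $S$ of radius comparable to $Ar_{Q_0}$. Summing and using \eqref{jn} finishes the proof.
\ep

Let $\cR$ be the class of $s$-regular measures with constant $C_0$ and unbounded support, in arbitrary Banach spaces, which are {\it reflectionless}, that is, $\Lambda(\id,\varphi)=0$ for all test functions. For $\mu\in\cR$ every continuous affine function is harmonic. The class is invariant under the rescalings $\mu\mapsto r^{-s}\mu(x+r\,\cdot)$.

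We take limits as follows. Let $\mu_j$ satisfy \eqref{reg} in $X_j$, with $0\in E_j$ and $\diam E_j\to\infty$. Let $Y$ be the ultraproduct of the $X_j$ along a free ultrafilter, and let $E\subset Y$ consist of the classes of bounded sequences $x_j\in E_j$. For all $R$ and $\eta$, the sets $E_j\cap B_R$ have $\eta$-nets of cardinality bounded independently of $j$. So $E$ is their pointed Gromov--Hausdorff limit along the ultrafilter, and the $\mu_j$ converge to a measure $\mu$ with unbounded support $E$ satisfying \eqref{reg}. Riemann sums over the nets show that integrals of uniformly Lipschitz scalar or vector functions with uniformly bounded supports pass to the limit.

Every test function $\varphi$ for $\mu$ is a limit of such functions $\varphi_j$ which are test functions for $\mu_j$: extend it from finer and finer nets, and subtract a vanishing multiple of a fixed bump. The parts of \eqref{lam} with $\|x-y\|<t$ or $\|y\|>1/t$ are uniformly $O(t)$ when $u=\id$, so $\Lambda(\id,\varphi_j)$ converges to $\Lambda(\id,\varphi)$. Consequently,
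\begin{equation}\label{lim}
\mu\in\cR\quad\mbox{whenever}\quad\omega_{A_j}(0,1)\le1/A_j\mbox{ for }\mu_j,\mbox{ with }A_j\to\infty.
\end{equation}
In particular, $\cR$ is closed under limits. For integer $s$, the $s$-planes in $Y$ through the origin are exactly the ultraproducts of such planes in $X_j$. Hence, for $x=(x_j)\in E$,
\begin{equation}\label{semi}
\beta_E(x,r)\le\lim\beta_{E_j}(x_j,r)\le2\beta_E(x,2r).
\end{equation}

\begin{lemma}\label{lCac}
If $u$ is harmonic and Lipschitz on bounded sets, then $\cE_R(u)\le CR^{-1}H_R(u)$.
\end{lemma}

\bp
We may take $R=1$. Let $\zeta(x):=\chi(\|x\|)$, and let $v:=u-c$, with $c$ chosen so that $\int\zeta^2v\,d\mu=0$. Then $H_1(v)\le CH_1(u)$. Use $\Lambda(v,\zeta^2v)=0$ with $B=B_2$, and the identity
\[
(v(x)-v(y))(\zeta^2v(x)-\zeta^2v(y))=(\zeta v(x)-\zeta v(y))^2-v(x)v(y)(\zeta(x)-\zeta(y))^2 .
\]
The first term on the right contributes at least $\frac12\cE_1(u)$. The second contributes at most $C\int_{B_4}v^2\,d\mu$, because $\int_{B_4}\|x-y\|^{1-s}d\mu(y)\le C$. By \eqref{tay} and the Cauchy--Schwarz inequality, the last term of \eqref{lam} is at most $CH_1(v)$.
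\ep

\begin{proposition}\label{pFin}
There is $N=N(s,C_0)$ such that the support of every $\mu\in\cR$ spans a space of dimension at most $N$.
\end{proposition}

\bp
Let $V$ be a space of finite dimension $d$ consisting of restrictions to $E$ of continuous linear functionals. By the Hahn--Banach theorem it suffices to bound $d$. The forms $H_R$ are positive definite on $V$ and increase with $R$. Also $H_R(u)\le C_uR^{s+2}$, so in a fixed basis $\det H_R\le C_VR^{(s+2)d}$.

Let $M:=4^{s+4}$. By the last bound, there is $R$ with
\[
\det H_{MR}\le M^{(s+9/4)d}\det H_R.
\]
Rescale so that $R=1$. The eigenvalues of $H_M$ relative to $H_1$ are at least $1$, so at most $d(s+9/4)/(s+5/2)$ of them exceed $M^{s+5/2}$. Therefore there is a subspace $V'\subset V$ with $\dim V'\ge d/(4s+10)$ on which $H_M\le M^{s+5/2}H_1$. For $u\in V'$,
\[
\int_{\|y\|\ge M}\frac{u^2\,d\mu}{(1+\|y\|)^{s+3}}\le\Big(\frac2M\Big)^{s+3}H_M(u)\le\frac12H_1(u),
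\]
and hence $H_1(u)\le2\int_{B_M}u^2\,d\mu$.

Cover $E\cap B_M$ by at most $C\eta^{-s}$ balls $U_i$ of radius $\eta<1$, centered on $E\cap B_M$, with bounded overlap. Suppose that $u\in V'$ has mean zero on each $U_i$. Then, by Lemma~\ref{lCac},
\[
\int_{B_M}u^2\,d\mu\le\sum_i\frac1{\mu(U_i)}\iint_{U_i\times U_i}|u(x)-u(y)|^2\,d\mu\,d\mu
\le C\eta\,\cE_{2M}(u)\le C\eta H_{2M}(u)\le C\eta H_1(u).
\]
If $\eta=\eta(s,C_0)$ is small, this forces $u=0$. Thus $\dim V'\le C\eta^{-s}$.
\ep

\begin{lemma}\label{lLio}
Let $s=n$ and let $\mu$ be Lebesgue measure on $\RR^n$, equipped with any norm. Then every harmonic function $g$ is affine.
\end{lemma}

\bp
Translations and mollifications preserve harmonicity, so we may assume that $g$ is smooth. Suppose that $H_R(g)\le CR^a$ for $R\ge1$, where $0\le a\le n+3$, and put $g_h:=g(\cdot+h)-g$. Comparing both $g(x)$ and $g(x+h)$ with the values of $g$ on $B(x,\|h\|)$, we find for large $R$ that
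\[
\int_{B_R}g_h^2\le C\|h\|\,\cE_{2R}(g)\le C_hR^{a-1}.
\]
If $a=0$, this gives $g_h=0$. If $a\ge1$, summation over dyadic annuli gives $H_R(g_h)\le C_hR^{a-1}$. Starting from $a=n+3$, we conclude that all differences of $g$ of order $n+4$ vanish. So $g$ is a polynomial, and $H_1(g)<\infty$ forces its degree to be at most one.
\ep

\begin{proposition}\label{pFlat}
Assume that $\cR\ne\emptyset$. Then $s$ is an integer $n$, and the following hold.
\begin{enumerate}
\item[(i)] If $\mu\in\cR$ is supported in an $n$-plane, then it is a multiple of Lebesgue measure on that plane.
\item[(ii)] Given $\eps,c>0$, there is $\eta>0$ such that for every $\mu\in\cR$ with $0\in E$ one can find $y\in E\cap B_c$ and $r\in[\eta,1]$ with $\beta(y,r)<\eps$.
\end{enumerate}
\end{proposition}

\bp
Let $\mu\in\cR$, and let $W$ be the affine hull of $E$. It is finite-dimensional by Proposition~\ref{pFin}. We claim that if $E\ne W$, then some blow-up of $\mu$ is supported in a proper subspace of $W$.

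Give $W$ a Euclidean structure, and take an open Euclidean ball in $W\setminus E$ whose boundary meets $E$, say at $0$. Then $\ell(y)\ge-C_\mu\|y\|^2$ on $E$ for some nonzero linear functional $\ell$ on $W$. Let $\psi_r$ be the multiple of $(1-\|x\|/r)_+$ with $\mu$-integral one. Apply \eqref{lam} to $u=\id$ and $\varphi=\psi_r-\psi_1$, with $r<1$ and $B=B_1$. The last term of \eqref{lam}, the contribution of $\psi_1$, and the contribution of $\psi_r$ over $B_{2r}\times B_{2r}$ are all $O(1)$. What remains is
\[
\int\psi_r(x)\int_{2r\le\|y\|<2}K(x-y)\,d\mu(y)\,d\mu(x)=-\int_{2r\le\|y\|<2}K\,d\mu+O(1).
\]
So the integral on the right is bounded uniformly in $r$. The negative part of $\ell(K(y))$ is integrable on $B_2$, and hence $\int_{B_2}|\ell(y)|\,\|y\|^{-s-1}d\mu<\infty$. It follows that every blow-up of $\mu$ at $0$ is supported in $\ker\ell$, as claimed.

Now blow up $\mu$ at an arbitrary point of $E$, and apply the claim repeatedly. After finitely many steps the support is a linear space, whose dimension is $s$ by \eqref{reg}. Thus $s=n\in\ZZ$. By a diagonal argument, this $n$-plane is a limit of rescalings of $E$ in balls shrinking to the chosen point. This proves (ii) with $\eta$ depending on $\mu$. If no uniform $\eta$ existed, a limit of counterexamples would contradict this, by \eqref{lim} and \eqref{semi}.

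It remains to prove (i). An $n$-regular measure cannot be supported in dimension $n-1$, so by the claim $E$ is the whole plane $\RR^n$. Thus $\mu=f\,dx$ with $f$ bounded above and below. Let $T$ be the Calder\'on--Zygmund operator on $\RR^n$ with the odd kernel $K$. Then $Tf$ is defined in $L^2_{\rm loc}$ modulo constants, and $\Lambda(\id,\varphi)=\int\varphi f\,Tf\,dx$. Lipschitz functions are dense in $L^2_{\rm loc}$, so $Tf$ is constant. For $\psi\in C_c^\infty$, integration by parts in the radial variable gives
\[
\sum_iT_i\partial_i\psi(x)={\rm p.v.}\int\frac{\psi(x)-\psi(y)}{\|x-y\|^{n+1}}\,dy=:L\psi(x).
\]
Hence $\int f\,L\psi\,dx=0$. The mollifications of $f$ are therefore bounded and harmonic with respect to Lebesgue measure. By Lemma~\ref{lLio}, $f$ is constant.
\ep

\begin{proposition}\label{pPer}
Let $s=n\in\ZZ$. There are $\eps_0>0$ and a nondecreasing function $\sigma$ with $\sigma(0+)=0$, depending only on $n$ and $C_0$, with the following property. If $\mu\in\cR$ and $\beta(x,r)\le\eps_0$, then $\beta(y,tr)\le\sigma(t)$ for all $t\le1$ and all $y\in E$ with $\|y-x\|\le r/2$.
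\end{proposition}

\bp
By Proposition~\ref{pFin}, $E$ and a plane nearly realizing $\beta(x,r)$ lie in a space of bounded dimension $d$. By John's theorem we identify it with $\RR^d$ so that $|\cdot|\le\|\cdot\|\le d\,|\cdot|$. Such norms form a compact family, so limits may be taken as ordinary weak limits in $\RR^d$. Define the excess by
\[
e(y,r)^2:=\inf_P\ r\int\frac{\dist(z,P)^2}{(r+\|z-y\|)^{n+3}}\,d\mu(z),
\]
where $P$ runs over all affine $n$-planes in $\RR^d$. We claim that there are $\eta\in(0,1)$ and $e_0>0$ such that
\begin{equation}\label{dec}
e(y,r)\le e_0\quad\Longrightarrow\quad e(y,\eta r)\le\tfrac12e(y,r).
\end{equation}

Fix $\eta$, to be specified below, and suppose that no $e_0$ works. Then there are $\mu_j\in\cR$ with $0<e_j:=e(0,1)\to0$ and $e(0,\eta)>e_j/2$. After rotations, nearly optimal planes have the form $\RR^n+p_j$ with $p_j\perp\RR^n$. The lower bound in \eqref{reg} gives $p_j\to0$. Along a subsequence the norms converge, and $\mu_j$ converges to a measure $\mu\in\cR$ supported in $\RR^n$. By Proposition~\ref{pFlat}(i), $\mu$ is a multiple of Lebesgue measure.

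Write $z=(z',z'')\in\RR^n\times\RR^{d-n}$ and put $u_j(z):=(z''-p_j)/e_j$. The components of $u_j$ are affine, hence harmonic for $\mu_j$. By the choice of the planes and Lemma~\ref{lCac},
\begin{equation}\label{bd}
H_1(u_j)\le C,\qquad\cE_R(u_j)\le C(R),
\end{equation}
both computed with $\mu_j$. Passing to a subsequence, $u_j\mu_j\to g\mu$ weakly, and $g$ satisfies \eqref{bd} by lower semicontinuity.

Let $\varphi$ be a test function for $\mu$, approximated by test functions $\varphi_j$ for $\mu_j$ as before. Consider the equation $\Lambda(u_j,\varphi_j)=0$. By \eqref{tay}, \eqref{bd} and the Cauchy--Schwarz inequality, the regions $\|x-y\|<t$ and $\|y\|>1/t$ contribute $O(t^{1/2})$ to it, uniformly in $j$. The rest passes to the limit by weak convergence. Hence the components of $g$ are harmonic, and $g$ is affine by Lemma~\ref{lLio}. Its coefficients are at most $C$, by \eqref{bd}.

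Next we show that
\begin{equation}\label{str}
\int_{B_1}|u_j(z)-g(z')|^2\,d\mu_j(z)\to0 .
\end{equation}
For $0<t<1$, let $S_tu_j(z)$ be the average of $u_j$ against the measure $(1-|z-w|/t)_+\,d\mu_j(w)$. Define $S_tg$ in the same way with $\mu$. By Jensen's inequality and \eqref{bd},
\[
\int_{B_1}|u_j-S_tu_j|^2\,d\mu_j\le Ct.
\]
For fixed $t$, $S_tu_j\to S_tg$ uniformly on $B_1\cap\{|z''|\le t/2\}$, and this set contains $E_j\cap B_1$ for large $j$. On it $|S_tg(z)-g(z')|\le Ct$. Letting $j\to\infty$ and then $t\to0$ proves \eqref{str}.

We now use the plane $\{z''=p_j+e_jg(z')\}$ in the definition of $e(0,\eta)$ and obtain
\[
\frac{e(0,\eta)^2}{e_j^2}\le C\eta\int\frac{|u_j(z)-g(z')|^2}{(\eta+\|z\|)^{n+3}}\,d\mu_j(z)\le o(1)+C\eta .
\]
Here we used \eqref{str} on $B_1$, and \eqref{bd} and the bound on $g$ outside $B_1$. The constant does not depend on $\eta$. If $C\eta\le1/8$, we have a contradiction, and \eqref{dec} follows.

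Finally, let $r=1$, $\beta(x,1)\le\eps_0$ and $\|y-x\|\le1/2$. Splitting the integral at $\|z-y\|=1/2$ gives
\[
e(y,r_0)^2\le C(\eps_0^2r_0^{-2}+r_0),\qquad r_0\le1.
\]
Choosing first $r_0$ and then $\eps_0$ small, we make this at most $e_0^2$. Iterating \eqref{dec}, we see that $e(y,t)\to0$ as $t\to0$, at a rate depending only on $n$ and $C_0$. Moreover, $\beta$ tends to zero uniformly as $e$ does. Indeed, a limit of rescaled measures whose excess tends to zero is supported in a plane, so its support is the whole plane by Proposition~\ref{pFlat}(i), and \eqref{semi} applies.
\ep

\section{The proof of the main result}

We begin with Theorem~\ref{tMain}. By Proposition~\ref{pCar}, for each $A$ there is an $A$-good cube. Rescale these cubes to unit size and let $A\to\infty$. By \eqref{lim} we obtain an element of $\cR$, and Proposition~\ref{pFlat} gives $s\in\ZZ$.

Fix $\eps\le\eps_0$, and call $Q\in\mathcal D$ {\it flat} if $\beta(x_Q,r_Q)\le\eps$. Let $\eta$ be given by Proposition~\ref{pFlat}(ii) for the parameters $\eps_0$ and $c_0/2$. Choose $m$ so large that
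\[
2\delta^m\le\eta,\qquad\sigma(2\delta^m/\eta)\le\eps/4 .
\]
We claim that if $A=A(s,C_0,\eps)$ is large enough, then every $A$-good cube $Q$ has the following two properties.
\begin{enumerate}
\item[(a)] If $Q$ is flat, then all its descendants $m$ generations down are flat.
\item[(b)] At least one descendant of $Q$, $m$ generations down, is flat.
\end{enumerate}
Suppose not. Then there are $j$-good cubes $Q_j$, for measures $\mu_j$ in spaces $X_j$, which all violate (a) or all violate (b). Normalize so that $x_{Q_j}=0$ and $r_{Q_j}=1$, and let $\mu\in\cR$ be the limit.

If (a) fails, then $\beta_E(0,1)\le\eps_0$ by \eqref{semi}. The centers of non-flat descendants converge to a point $y$ with $\|y\|\le1/2$ and $\beta_E(y,2\delta^m)\ge\eps/2$. This contradicts Proposition~\ref{pPer}.

If (b) fails, take $y=(y_j)\in E\cap B_{c_0/2}$ and $r\in[\eta,1]$ with $\beta_E(y,r)\le\eps_0$. Along the ultrafilter $y_j\in Q_j$. The centers of the descendants of $Q_j$ containing $y_j$ converge to a point $y'$ with $\|y'-y\|\le\delta^m/2\le r/2$. By Proposition~\ref{pPer}, $\beta_E(y',2\delta^m)\le\eps/4$. By \eqref{semi} these descendants are flat along the ultrafilter, which is again a contradiction. The claim is proved.

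Now fix $Q_0\in\mathcal D$. Among its descendants $mi$ generations down, let $f_i$, $g_i$ and $b_i$ be the total measures of the flat, non-flat and $A$-bad cubes, respectively. A descendant $m$ generations down carries at least a fixed fraction $c\in(0,1)$ of the measure of its ancestor. Hence (a) and (b) give
\[
f_{i+1}\ge f_i+c\,g_i-b_i .
\]
Since $0\le f_i\le\mu(Q_0)$, summation and Proposition~\ref{pCar} yield
\[
c\sum_ig_i\le\mu(Q_0)+\sum_ib_i\le C\mu(Q_0).
\]
Applying this to the cubes of the first $m$ generations in $Q_0$, we find that the non-flat cubes in $Q_0$ have total measure at most $C\mu(Q_0)$. For $y\in Q$ and $\delta r_Q/2<r\le r_Q/2$ we have $\beta(y,r)\le C\beta(x_Q,r_Q)$. Since $\eps$ is arbitrarily small, \eqref{bwgl} follows. \ep

We turn to Theorem~\ref{tLim}. By Egorov's theorem, $R_{\eps,2\eps}\,\mu\to0$ uniformly on a set of positive measure. Let $x$ be a density point of this set. The functions $R_{\eps,2\eps}\,\mu$ are uniformly bounded, and $F_{2^{-k}r,\,2^kr}$ is a sum of $2k$ averages of them. So for fixed $k$ and $A$, the mean of $\|F_{2^{-k}r,\,2^kr}\|$ over $B(x,Ar)$ tends to zero with $r$. By \eqref{app},
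\[
\limsup_{r\to0}\omega_A(x,r)\le C(A)2^{-k}
\]
for all large $k$. Thus $\omega_A(x,r)\to0$ for each $A$. By \eqref{lim} the class $\cR$ is nonempty, and $s\in\ZZ$ by Proposition~\ref{pFlat}. \ep

It remains to prove Theorem~\ref{tConv}. Let $s$ be small and $\lambda:=2^{-1/s}$. The implied constants below are absolute. We use the $J$-convexity theorem of James and Sch\"affer--Sundaresan (see \cite[Chapter 11]{Pi2}). It says that if $X$ is not superreflexive, then for every $p$ there are $x_1,\dots,x_{2^p}$ in the unit ball such that
\[
\Big\|\sum_{i\le k}x_i-\sum_{i>k}x_i\Big\|\ge2^p-\lambda\qquad\mbox{for all }k.
\]
Index the dyadic blocks of $\{1,\dots,2^p\}$ by words $w$ in the letters $\pm1$, and let $m_w$ be the average of the $x_i$ over a block. Then $\|m_w\|\le1$ and $m_{w\pm}=m_w\pm d_w$. Applying a norming functional of the vector above, with $k$ at the middle of the block, we get $1-\lambda\le\|d_w\|\le1$.

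Consider families $a=(a_w)_{|w|<p}$ in the span of the $x_i$ with $\|a_w-d_w\|\le1/10$. For $\omega=(\omega_0,\dots,\omega_{p-1})\in\{\pm1\}^p$ put
\[
x(\omega):=\frac12\sum_{k<p}\lambda^k\omega_k\,a_{\omega|k},
\]
where $\omega|k$ is the initial word of length $k$. If $\omega$ and $\omega'$ first differ at the index $k$, then
\begin{equation}\label{sep}
x(\omega)-x(\omega')=\lambda^k\big(\omega_k\,a_{\omega|k}+O(\lambda)\big).
\end{equation}
Let $G_k(\omega)$ be the integral of $K(x(\omega)-x(\omega'))$ over these $\omega'$, with respect to the uniform probability. Since $\lambda^{-s}=2$, we obtain from \eqref{sep} that
\[
G_k(\omega)=\tfrac12\,\omega_kK(a_{\omega|k})+O(\lambda).
\]
For $j<k$, the oscillation of $G_j$ on a cylinder of length $k$ is $O(\lambda^{k-j})$.

Let $A_w$ be the mean of $\sum_{j<|w|}G_j$ over the cylinder $w$. By antisymmetry, $G_{|w|}$ has mean zero on this cylinder, so $A_{w+}+A_{w-}=2A_w$. By the preceding estimates,
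\[
b_w(a):=A_{w+}-A_{w-}=K(a_w)+O(\lambda).
\]
The inverse of $K$ is $K^{-1}(v)=v\|v\|^{-1-1/s}$. Hence
\[
a\longmapsto\Big(K^{-1}\big(d_w+K(a_w)-b_w(a)\big)\Big)_{|w|<p}
\]
is a continuous map whose values satisfy $\|a_w-d_w\|=O(\lambda/s)$. For small $s$ this is less than $1/10$, so the map has a fixed point by Brouwer's theorem. At the fixed point $b_w=d_w$, and so $A_w=\frac12(m_w-m_\emptyset)$. Therefore $\|A_w\|\le1$, and
\begin{equation}\label{ps}
\Big\|\sum_{j<k}G_j(\omega)\Big\|\le C\qquad\mbox{for all }\omega\mbox{ and }k\le p .
\end{equation}

Letting $p\to\infty$ along a free ultrafilter, we obtain vectors $a_w$ in the ultrapower of $X$, for all finite words $w$. The corresponding map $x(\omega)$ on infinite sequences still satisfies \eqref{sep} and \eqref{ps}. Let $\mu$ be the image of the uniform probability under this map. By \eqref{sep}, $\mu$ is $s$-regular, and $R_{\eps,r}\,\mu(x(\omega))$ differs by a bounded amount from a sum $\sum_{k_1\le j<k_2}G_j(\omega)$. By \eqref{ps}, it is uniformly bounded. \ep

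\end{document}
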